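\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sExt}{\mathcal Ext}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corol}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{ex}[lemma]{Example}

\begin{document}
\title[The optimal postulation of nodes]{Halphen conditions, speciality and the optimal postulation of nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14H50}

\begin{abstract}
Consider the smooth connected space curves of degree $d$ and speciality $e$ lying on no surface of degree less than $s$. For $d>(s-1)^2+1$, and for all $s$ and $e$, we determine the smallest Hilbert function of the nodes of a general plane projection. We also determine the maximal genus of these curves, with no assumption on $d$ if $e\ge s-1$.
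\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $C\subset\pp^3$ be a smooth connected curve of degree $d$, genus $g$ and index of speciality $e$, lying on no surface of degree less than $s$. Let $N$ be the set of nodes of a general plane projection of $C$. The least degree of a curve through $N$ is $\alpha=d-3-e$, and lower bounds for the first difference $\partial h_N$ of the Hilbert function of $N$ give upper bounds for $g$.

Chiantini, Chiarli and Greco \cite[Theorem 4.2]{CCG} bound $\partial h_N$ from below by a recursively defined function $\Delta$. For $d>s(s-1)$ they prove that $\Delta$ is attained when $\alpha$ is as small as possible, by the Halphen curves. For larger $\alpha$ they construct extremal curves when $s\le4$, and they leave the general question of sharpness open.

We show that $\Delta$ is not sharp in general, and we find the function which is. For $d>s(s-1)$ the answer is
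$$
\partial h_N(d-3-i)\ \ge\ h_Z(i)\qquad(0\le i\le e),
$$
where $Z$ is a set of $\alpha$ points in the plane, residual to a collinear set in a complete intersection of type $(s-1,\lceil\alpha/(s-1)\rceil)$. So the tail of $\partial h_N$ is governed by Halphen's function for the pair $(\alpha,s-1)$. For each triple $(d,s,e)$ which occurs, a single curve gives equality for all $i$.

We do not need $d>s(s-1)$, however. The main results (Theorems \ref{main} and \ref{sharp}) give the optimal bound for every value of $\partial h_N$ when $d>(s-1)^2+1$. When $e\ge s-1$ they also give, in every degree, the triples $(d,s,e)$ which occur and the exact maximal genus. The maximal genus remains undetermined only when $e\le s-2$ and $d\le\binom{s+1}2$.

If one forgets $e$, one is back to Halphen's problem. This was solved for $d>s(s-1)$ in \cite{GP1}. For $\frac13(s^2+4s+6)\le d\le s(s-1)$ the answer was conjectured by Hartshorne and Hirschowitz \cite{HH}; see \cite{MS} for the cases due to Hartshorne, Gruson--Peskine, Ellia, Strano and Macr\`\i--Schmidt. Their bound follows from our estimates (Corollary \ref{rangeB}), and their curves are one ingredient of our examples.

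The plan is the following. Section 1 lists the results we quote. In Section 2 we prove a lifting theorem. Roughly, if the $h$-vector of the general plane section drops by exactly one, then $C$ is a component of the zero scheme of a section of a rank two reflexive sheaf with known $c_1$ and $c_2$. This forces $e$ to be large. In Section 3 we deduce the bounds.

The remaining sections are devoted to sharpness. For low speciality we use line bundles without cohomology on smooth surfaces of arbitrary degree (Section 4). For high speciality we build non-reduced curves from the multiple lines of \cite{BLS} and \cite{SS} (Section 5), and we link them to smooth curves (Section 6).

\section{Preliminaries and known results}

The ground field $k$ is algebraically closed of characteristic zero. We keep the notation of the Introduction, with $s\ge2$, and we put
$$m:=e+1=d-2-\alpha .$$
We agree that $\binom ab=0$ for $a<b$. A sheaf is \emph{acyclic} if all its cohomology groups vanish, including $H^0$.

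\begin{rem}
By \cite[Remark 1.1 and Proposition 1.2]{CCG}, $\partial h_N(j)=j+1$ for $0\le j<\alpha$ and $\partial h_N(j)=0$ for $j>d-3$. The other values are
\begin{equation}\label{eta}
\eta(i):=\partial h_N(d-2-i)=h^0(\OO_C(i))-h^0(\OO_C(i-1))-i-1
\end{equation}
for $1\le i\le m$. Hence, for $0\le j\le m$,
\begin{equation}\label{sum}
\sum_{i=1}^j\eta(i)=h^0(\OO_C(j))-\binom{j+2}2,\qquad
g=\binom{d-1}2-\binom{\alpha+1}2-\sum_{i=1}^m\eta(i).
\end{equation}
\end{rem}

Laudal's Lemma \cite{L,GP2} says that, if $d>(s-1)^2+1$, the general plane section of $C$ lies on no curve of degree $<s$. We also need Strano's Lemma \cite{St} and its dual.

\begin{lemma}\label{socle}
Let $X\subset\pp^3$ be a locally Cohen--Macaulay curve, and let $Z$ be its general plane section, with homogeneous ideal $I_Z$ in the plane.
\begin{itemize}
\item[(a)] If $H^0(\II_X(i))\to H^0(\II_Z(i))$ is not onto, $I_Z$ has a minimal relation of degree $\le i+2$.
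\item[(b)] If $H^1(\II_X(i))\to H^1(\II_Z(i))$ is not zero, $I_Z$ has a minimal generator of degree $\ge i+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $W$ be a graded module of finite length and $x$ a general linear form. The Socle Lemma of \cite{HU} states that, if $x$ is not injective on $W_l$, then $W/xW$ has a non-zero socle element of degree $\le l$. For (a) take $W=H^1_*(\II_X)$ and $l=i-1$. Then $W/xW\subseteq H^1_*(\II_Z)$, whose socle in degree $j$ corresponds to the relations of degree $j+3$. For (b) apply the Socle Lemma to the dual of $W$. It shows that $(0:_Wx)$, which is a quotient of $I_Z(1)$, has a minimal generator of degree $\ge i$.
\end{proof}

For $\mu\ge1$ put
$$
\psi(\mu):=\Big\lfloor\frac{(\mu+1)(\mu+2)}6\Big\rfloor\quad(\mu\ne5,7),\qquad\psi(5):=6,\quad\psi(7):=11 .
$$
This is the strictly increasing sequence $1,2,3,5,6,9,11,15,\dots$. Put also
$$
\theta(t):=\begin{cases}
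\binom{s+2}2+\binom{t-s-1}2-\psi(2s+2-t)&\text{ if }s+2\le t\le2s+1,\\
s(t-s)&\text{ if }t\ge2s.
\end{cases}
$$
The two expressions agree where both apply, and
\begin{equation}\label{growth}
\theta(t+1)-\theta(t)\ge\min\{t-s,\,s\}\ge2 .
\end{equation}
For $s+3\le t\le2s-1$, $\theta(t)$ is the number $A(s,t-4)$ of \cite{HH}. The next two theorems are also recalled in the introduction of \cite{MS}.

\begin{thm}[{\cite[Theorem 1.1]{H}}]\label{hart}
Let $E$ be a rank two reflexive sheaf on $\pp^3$ and $H$ a general plane. If $H^0(E(i-1))=0$ and $\mu:=c_1(E(i))+2\ge3$, then $\chi(E_H(i))\le\psi(\mu)$.
\end{thm}

This is Hartshorne's lower bound for $c_2$, rewritten by means of the formula
\begin{equation}\label{RR}
\chi(E_H(i))=\tfrac12(i+1)(i+2)+\tfrac12(i+c_1+1)(i+c_1+2)-c_2 .
\end{equation}

\begin{thm}[\cite{HH}]\label{HHcurves}
Let $s+3\le\tau\le2s-2$ and $\theta(\tau)\le d\le\theta(\tau+1)-(\tau-s)$. Then there is a smooth connected curve of degree $d$ and genus $(s-1)d+1-\binom{s+2}3+\binom{\tau-s}3$ lying on no surface of degree $<s$.
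\end{thm}

A multiple structure $A$ on a line $L$ is \emph{primitive} if it is locally a divisor on a smooth surface. Its \emph{type} is the degree of the line bundle $\II_L/(\II_A+\II_L^2)$.

\begin{thm}[\cite{BLS}, {\cite[Theorem 1.1]{SS}}]\label{lines}
For every positive $p\equiv2\pmod3$ there is a primitive structure $A$ on $L$, of degree $p$ and type $(p-2)/3$, lying on no surface of degree $p-1$.
\end{thm}

For this $A$ the sheaf $\II_A/\II_L^p$ has a filtration with quotients $\OO_L(-\frac{p+4}3-i)^{i+1}$, $0\le i\le p-2$. So $(\II_A/\II_L^p)(p-1)$ has $\chi=0$. As it has no sections, it is acyclic.

\section{Plane sections and a lifting theorem}

Let $K=k(a_0,a_1,a_2)$, and let $H$ be the generic plane $x_3=a_0x_0+a_1x_1+a_2x_2$, with coordinate ring $R=K[x_0,x_1,x_2]$. The scheme $\Gamma=C\cap H$ is integral over $K$, so its ideal $I\subset R$ is prime. It has the same Betti numbers as a general plane section of $C$. Put
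\begin{gather*}
h(i)=\dim(R/I)_i,\qquad b(i)=h(i)-h(i-1),\\
\beta(i)=\dim I_i,\qquad\mu(i)=\beta(i)-\beta(i-1)=i+1-b(i).
\end{gather*}
Let $s_1\le s_2$ be the degrees of the first two minimal generators of $I$. Recall that $b(i)=\min\{i+1,s_1\}$ for $0\le i<s_2$, and that $b$ is non-increasing from $s_1-1$ on. For $1\le i\le m$ the restriction sequence gives
\begin{equation}\label{etah}
\eta(i)+i+1\ge h(i),
\end{equation}
with equality if and only if $H^1(\II_C(i-1))\to H^1(\II_C(i))$ is onto. In particular $h(m)\le d-h^1(\OO_C(e))<d$, whence $b(i)>0$ for $0\le i\le m+1$.

Let $0\to F_1\to F_0\to I\to0$ be the minimal resolution, and let $p_i$, $q_i$ be the numbers of generators of degree $i$ of $F_0$, $F_1$. Given $j$, let $F_0'$ be spanned by the generators of $F_0$ of degree $\le j$, and $F_1'$ by those of $F_1$ of degree $\le j+1$. Put $M_j=F_0'/F_1'$. Denote by $\rho_j$ its rank and by $\MM_j$ the associated sheaf. Computing $\beta$ from the resolution we find
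\begin{equation}\label{rank}
\mu(j+1)-\mu(j)=1+b(j)-b(j+1)=\rho_j+p_{j+1}=\rho_{j+1}+q_{j+2}.
\end{equation}
The module $M_j$ maps onto the ideal $J$ generated by $I_{\le j}$. By the snake lemma the kernel is $\ker(F_1/F_1'\to F_0/F_0')$, so it is reflexive and vanishes in degrees $\le j+1$.

\begin{lemma}\label{bundle}
Assume $j\ge s_2$ and $b(j)>0$. Then $\MM_j$ is a $j$-regular vector bundle, $\rho_j\ge2$, and $\chi(\MM_j(i))=\beta(i)$ for $i=j-1,j$. In particular $b(j)<b(j-1)$. If $\rho_j=2$, then
$$c_1(\MM_j)=-(j+1+b(j)),\qquad c_2(\MM_j)=h(j)+\binom{b(j)}2 .$$
\end{lemma}

\begin{proof}
As $b(j)>0$, we have $F_1'\ne F_1$. The module $\Ext^1(I,R)$ is torsion free of rank one over the one-dimensional domain $R/I$. The module $\Ext^1(M_j,R)$ is its quotient by the image of $(F_1/F_1')^\vee$, which is non-zero by minimality. So $\Ext^1(M_j,R)$ has finite length and $\MM_j$ is locally free.

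A form of least degree in $I$ is irreducible, so $J$ has height two and its sheaf is not invertible. This excludes $\rho_j=1$, which would give $M_j=J$. The regularity and the values of $\chi$ are read from the resolution $F_1'\to F_0'$. The rest follows from \eqref{rank} and \eqref{RR}.
\end{proof}

In the next proof we differentiate with respect to the plane. This device is standard in the lifting problem; see \cite{GP2}, \cite{St} and \cite{Gr}. For other conditions imposed on $C$ by the Betti numbers of $\Gamma$ see \cite{HU} and \cite{Go}.

\begin{thm}\label{lift}
Assume $j\ge s_2$, $b(j)>0$, $\rho_j=2$ and $q_{j+2}=0$. Then:
\begin{itemize}
\item[(a)] there is a rank two reflexive sheaf $E$ on $\pp^3$ such that $E_H\cong\MM_j$ and $h^0(E(i))\le h^0(\II_C(i))$ for $i\le j$;
\item[(b)] $h(j)\ge\alpha+j+1-\binom{b(j)-1}2$.
\end{itemize}
The assumptions hold whenever $j\ge s_2$ and $b(j+1)=b(j)-1>0$.
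\end{thm}

\begin{proof}
The last sentence follows from \eqref{rank}, since $\rho_j,\rho_{j+1}\ge2$.

Put $\tau=j+1+b(j)$. We have an exact sequence
\begin{equation}\label{serre}
0\to R(-\tau)\to M_j\to J\to0,
\end{equation}
and $\tau\ge j+3$ because $q_{j+2}=0$. As $M_j$ has depth $\ge2$, $J$ is the saturated ideal of a finite scheme $\Gamma'\supseteq\Gamma$, of degree $c_2(\MM_j)$.

We first lift $\Gamma'$. The derivations $D_{uv}=x_u\,\partial/\partial a_v-x_v\,\partial/\partial a_u$ of $R$ kill $x_0,\dots,x_3$, so they preserve $I$. They raise degrees by one. For $F\in I_j$ we have
$$x_0D_{12}F+x_1D_{20}F+x_2D_{01}F=0 .$$
This Koszul cycle is a boundary, because $\operatorname{Tor}_1(I,K)_{j+2}=0$. Hence $D_{uv}F\in R_1I_j$, and the $D_{uv}$ preserve $J$.

After a linear change of $x_0,x_1,x_2$ over $k$, we may assume that $\Gamma'$ lies in the chart $x_0=1$. Eliminating $a_0$, we see that $K[x_1,x_2]$ is a localization of $k[x_1,x_2,x_3][a_1,a_2]$, on which $D_{01}$ and $D_{02}$ act as $\partial/\partial a_1$ and $\partial/\partial a_2$. In characteristic zero an ideal stable under these two derivations is extended from $k[x_1,x_2,x_3]$. Take the closure of the resulting scheme and remove its isolated and embedded points. We get a locally Cohen--Macaulay curve $X\supseteq C$, defined over $k$, with $X\cap H=\Gamma'$.

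Next we lift \eqref{serre}. Since $\MM_j$ is $j$-regular, $h^1(\II_{\Gamma'}(\tau-3))=1$ and $h^1(\II_{\Gamma'}(i))=0$ for $i\ge\tau-2$. The latter gives $H^2(\II_X(\tau-3))=0$. As $J$ is generated in degrees $\le\tau-3$, Lemma \ref{socle}(b) now shows that
$$H^1(\II_{\Gamma'}(\tau-3))\to H^2(\II_X(\tau-4))\otimes K$$
is an isomorphism. By duality there is an extension
$$0\to\OO(-\tau)\to E\to\II_X\to0$$
with $E_H\cong\MM_j$. The sheaf $E$ has homological dimension $\le1$. It is locally free along $H$, hence outside a finite set. So it is reflexive, and (a) follows.

The class of the extension is a section $\xi$ of $\omega_X(4-\tau)$ which generates it outside a finite set. Put $l=\deg X-d$. Then $l\le\binom{b(j)}2\le\binom{s_1}2<d$. So $X=C\cup Y$, where $Y$ has degree $l$ and does not contain $C$. Projecting $Y$ from a general point we find a form $G$ of degree $l$ vanishing on $Y$ and not on $C$. The section $G\xi$ is non-zero and is killed by $\II_C$, so it lies in $H^0(\omega_C(4-\tau+l))$. Therefore
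$$d-3-\alpha=e\ge\tau-4-l=j+b(j)-3+d-h(j)-\binom{b(j)}2,$$
which is (b).
\end{proof}

For $i\ge s$ put
$$\Psi_i(b):=\theta(i+1+b)-\binom b2\quad(1\le b\le s),\qquad\Psi_i(b):=\Psi_i(s)\quad(b>s).$$
By \eqref{growth}, $\Psi_i$ is strictly increasing on $[1,s]$. Note that $\Psi_i(s)=s(i+1)-\binom s2$, and that $\Psi_s(b)=\binom{s+2}2-\psi(s+1-b)$ for $b\le s$.

Put $\varepsilon_i=1$ if $i=s$, $s_1<s$ and $H^1(\II_C(s-1))\ne0$. In all other cases put $\varepsilon_i=0$.

\begin{prop}\label{head}
Assume $m\ge s$, and let $s\le i\le m+1$. Then:
\begin{itemize}
\item[(a)] if $b(i)<s$, then $i\ge s_2$, and $b$ decreases strictly from $i-1$ until it vanishes;
\item[(b)] $h(i)+\varepsilon_i\ge\Psi_i(b(i))$.
\end{itemize}
\end{prop}

\begin{proof}
If $s_1<s$, then $I$ has a relation of degree $\le s_1+2$ by Lemma \ref{socle}(a), whence $s_2\le s_1+1\le s$. If $s_1\ge s$, then $b(i)<s$ forces $i\ge s_2$. So (a) follows from Lemma \ref{bundle}. We prove (b) in three steps.

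\emph{Step 1: $i=s$, apart from two cases.} If $\mu(s)=0$ there is nothing to prove. Otherwise we must show $\beta(s)\le\psi(\mu(s))+\varepsilon_s$. This is clear if $s_1\ge s$, since then $\beta(s)=\mu(s)$. Let $s_1<s$. We claim that for $s_1\le j<s$
\begin{equation}\label{alt}
\mu(j+1)\ge\mu(j)+3\qquad\text{or}\qquad\beta(j+1)\le\psi(\mu(j+1)).
\end{equation}
Assume that the first inequality fails. Since $\rho_{j+1}\ge2$, \eqref{rank} gives $\mu(j+1)=\mu(j)+2$ and $q_{j+2}=0$. If $j<s_2$, then $j=s_1=s_2-1$ and there is no relation of degree $\le s_1+2$, which is absurd. So Theorem \ref{lift} gives a sheaf $E$, with $H^0(E(j))=0$. We have $\chi(E_H(j+1))=\beta(j)+\mu(j)+2$, so Theorem \ref{hart} yields
\begin{equation}\label{use}
\beta(j)+\mu(j)+2\le\psi(\mu(j)+2).
\end{equation}
This proves \eqref{alt}.

The polynomial $P(\mu)=(\mu+1)(\mu+2)/6$ satisfies $P(\mu)=P(\mu-3)+\mu$, and $P(\mu)\ge\mu$ for all integers $\mu$. So \eqref{alt} gives, by induction, $\beta(j)\le P(\mu(j))$ for $s_1\le j\le s$. Hence $\beta(s)\le\psi(\mu(s))$, unless $(\mu(s),\beta(s))$ is $(5,7)$ or $(7,12)$.

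\emph{Step 2: the two cases.} Here $\beta(s)=\psi(\mu(s))+1$, and we must show that $H^1(\II_C(s-1))\ne0$. By Step 1, the values of $\mu$ at $s-2,s-1,s$ are $0,2,5$ or $1,4,7$. In both cases $s_2=s-1$. In the second case $s_1=s-2$, so $q_s\ge1$. Thus $\rho_{s-1}=2$ in both cases, by \eqref{rank}. If $q_{s+1}=0$, Theorem \ref{lift} applies with $j=s-1$, and \eqref{use} reads $6\le5$ or $11\le9$. So $q_{s+1}\ge1$, and $\rho_s=2$ by \eqref{rank}.

Suppose that $H^1(\II_C(s-1))=0$, and put $V=H^0(\II_C(s))$. Then $V\otimes K\cong I_s$. Every linear relation among the elements of $I_s$ lifts to $V\otimes K$, because the equation of $H$ is a non-zero-divisor on $\OO_C$. Let $\mathcal G$ be the quotient of $V\otimes\OO(-s)$ by the linear relations, and let $E=\mathcal G^{\vee\vee}$. The module $M_s$ is $s$-regular and maps injectively to $I$ in degrees $\le s+1$, so $E_H\cong\MM_s$.

The sheaves $E$ and $\mathcal G$ agree outside a finite set, so $\mathcal G\to\II_C$ induces a map $E\to\II_C$. Its kernel is a line bundle, of degree $-(s+1+b(s))$ as one sees on $H$. Thus $H^0(E(s-1))=0$, and Theorem \ref{hart} gives $\beta(s)\le\psi(\mu(s))$, a contradiction.

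\emph{Step 3: from $i$ to $i+1\le m+1$.} Put $b'=b(i+1)$. If $b'\ge s$, then $b(i)\ge s$ and $s_1\ge s$. So $h(i+1)\ge\Psi_i(s)+s=\Psi_{i+1}(s)$.

If $b'<s$, then $b(i)\ge b'+1$ by (a). Since $\Psi_{i+1}(b')=\Psi_i(b'+1)+b'$, it is enough to have $h(i)\ge\Psi_i(b'+1)$. This is known, unless $i=s$ and we are in one of the cases of Step 2. In those cases $b(s)\ne b'+1$, for otherwise Theorems \ref{lift} (with $j=s$) and \ref{hart} would give $\beta(s)\le\psi(\mu(s))$. So $b'+2\le b(s)<s$, and $h(s)=\Psi_s(b(s))-1\ge\Psi_s(b'+1)$.
\end{proof}

\section{The optimal node function}

The function $\gamma(t):=\theta(t)-t+1$ is strictly increasing by \eqref{growth}. For $t\ge2s$ it equals $(s-1)(t-s-1)$.

\begin{defn}\label{Phi}
Let $d,s,m$ be given, and let $\alpha=d-2-m$. If $m<s$, put $\Phi(i)=\binom{i+1}2$ for $1\le i\le m$.

If $m\ge s$, let $t\ge s+2$ be the least integer with $\gamma(t)\ge\alpha$, and put
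$$\kappa:=\gamma(t)-\alpha,\qquad s^*:=\max\{s,\,t-s\}.$$
For $1\le i\le m$ define
$$
\Phi(i):=\begin{cases}
\binom{i+1}2-\binom{i-s+2}2&\text{ if }i<s^*,\\[2pt]
\alpha-\binom{t-i-2}2+\min\{\kappa,\,t-i-3\}&\text{ if }i\ge s^*.
\end{cases}
$$
\end{defn}

\begin{thm}\label{main}
Let $C\subset\pp^3$ be a smooth connected curve of degree $d$ and speciality $m-1$, lying on no surface of degree $<s$. Then:
\begin{itemize}
\item[(a)] if $m\ge s$, then $d\ge\theta(m+3)$;
\item[(b)] $\partial h_N(d-2-i)\ge\Phi(i)$ for $s<i\le m$, and
$$\sum_{i=1}^{\min\{s,m\}}\partial h_N(d-2-i)\ \ge\sum_{i=1}^{\min\{s,m\}}\Phi(i);$$
\item[(c)] if $d>(s-1)^2+1$, then $\partial h_N(d-2-i)\ge\Phi(i)$ for all $1\le i\le m$.
\end{itemize}
In particular
\begin{equation}\label{genus}
g\le\binom{d-1}2-\binom{\alpha+1}2-\sum_{i=1}^m\Phi(i).
\end{equation}
\end{thm}

\begin{proof}
For $0\le j\le\min\{m,s-1\}$, formula \eqref{sum} gives
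\begin{equation}\label{low}
\sum_{i=1}^j\eta(i)=\sum_{i=1}^j\Phi(i)+h^1(\II_C(j)).
\end{equation}
If $d>(s-1)^2+1$, then $s_1\ge s$ by Laudal's Lemma. So $\varepsilon_s=0$, and $\eta(i)\ge\binom{i+1}2$ for $i<s$ by \eqref{etah}. It remains to prove, when $m\ge s$, part (a) and the inequality
\begin{equation}\label{goal}
h(i)+\varepsilon_i\ge i+1+\Phi(i)\qquad(s\le i\le m).
\end{equation}
Indeed (b) and (c) then follow from \eqref{etah} and \eqref{low}, and \eqref{genus} follows from \eqref{sum}.

By Proposition \ref{head} we have $d\ge h(m+1)\ge\Psi_{m+1}(1)=\theta(m+3)$, which is (a). Equivalently $\alpha\ge\gamma(m+3)$, so $t\ge m+3$.

We claim that for $s\le i\le m$ and $0\le u\le s-2$
\begin{equation}\label{min}
h(i)+\varepsilon_i\ge\min\Big\{\Psi_i(u+2),\ \alpha+i+1-\binom u2\Big\}.
\end{equation}
If $b(i)\ge u+2$, this is Proposition \ref{head}(b). Otherwise $b(i)\le u+1<s$, and Proposition \ref{head}(a) applies. If $b(i+1)\le u-1$, it gives $h(i)\ge d-\binom u2$, and $d>\alpha+i+1$. In the remaining case $b(i)=u+1$ and $b(i+1)=u>0$, and \eqref{min} follows from Theorem \ref{lift}(b).

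If $i\ge s^*$, take $u=t-i-3$. Then $\Psi_i(u+2)=\alpha+i+1+\kappa-\binom{u+1}2$, and the minimum in \eqref{min} is $i+1+\Phi(i)$.

If $s\le i<s^*$, take $u=s-2$. Then $\Psi_i(s)=i+1+\Phi(i)$. Moreover $\alpha>\gamma(s+i)=(s-1)(i-1)$, which amounts to $\alpha-\binom{s-2}2\ge\Phi(i)$. This proves \eqref{goal}.
\end{proof}

\begin{ex}
The function $\Delta$ of \cite{CCG} depends also on $n=h^0(\OO_C(1))-1$. We take $n=3$, as in the study of sharpness in \cite[Section 5]{CCG}; we do not pursue refinements for $n>3$.

Let $d=s^2$ and $s\le m\le2s-4$. Then $t=2s+1$ and $\kappa=m-s+2$, while the tail of $\Delta$ is that of a complete intersection of type $(s,s)$. One finds
$$\Phi(i)-\Delta(d-2-i)=\min\{2s-3-m,\ i-s+1\}>0\qquad(s\le i\le m).$$
For instance, let $(d,s,e)=(36,6,6)$. From $\alpha=27$ on, the values of $\Delta$ are $22,19,15,10,6,3,1$, and ours are $24,20,15,10,6,3,1$. The bound for the genus drops from $141$ to $138$.
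\end{ex}

The following consequence of Proposition \ref{head} is the bound conjectured in \cite{HH}. We shall need its case of equality.

\begin{corol}\label{rangeB}
Let $s+3\le\tau\le2s-2$ and $\theta(\tau)\le d<\theta(\tau+1)$. Put $d_0=\theta(\tau+1)-(\tau-s-1)$. Then
$$g\le(s-1)d+1-\binom{s+2}3+\binom{\tau-s}3+\binom{d-d_0+1}2 .$$
If $d<d_0$ and equality holds, then $e=\tau-4$ and $H^1(\II_C(s-1))=H^1(\II_C(s))=0$.
\end{corol}

\begin{proof}
By Riemann--Roch,
$$g=(s-1)d+1-\binom{s+2}3-h^1(\II_C(s-1))+\sum_{i=s}^m\big(d-\eta(i)-i-1\big).$$
So the inequality is strict if $m<s$. Otherwise $m\le\tau-3$ by Theorem \ref{main}(a). Let $s\le i\le m$. According as $b(i)<\tau-i$ or $b(i)\ge\tau-i$, Proposition \ref{head} gives
$$d-h(i)\le\binom{\tau-i-1}2\quad\text{or}\quad d-h(i)\le\binom{\tau-i-1}2+d-d_0-(i-s)+\varepsilon_i .$$
Summing and using \eqref{etah} we get the bound. If $d<d_0$, the first of these inequalities always holds. Equality in the bound then forces $m=\tau-3$, $H^1(\II_C(s-1))=0$, and equality in \eqref{etah} for $i=s$. Hence $H^1(\II_C(s))=0$.
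\end{proof}

\section{Curves on surfaces of arbitrary degree}

In this section we attain $\Phi$ when $m<s$ or $m<s^*$. The idea is to deform a direct sum of line bundles supported on quadrics and on at most one cubic.

\begin{prop}\label{acyclic}
Let $s\ge2$, $c\ge1$ and $j_0\ge1$. There are a smooth surface $S\subset\pp^3$ of degree $s$ and an acyclic line bundle $\FF$ on $S$ such that $H^1(\FF(-j))=0$ for $1\le j\le j_0$ and $h^2(\FF(-1))=c$. If $s$ is even, we may also require $\Ext^2_{\pp^3}(\FF,\FF(-1))=0$.
\end{prop}

\begin{proof}
On a smooth quadric the sheaf $\OO(-1,-w)$, $w\ge0$, is acyclic and its negative twists have no $H^1$. Its twist by $-1$ has $\chi=w$. On a smooth cubic the same holds for $\OO(-Q)$, with $\chi=v$, where $Q$ is a smooth rational curve of degree $v$. Such a $Q$ exists for every $v\ge1$ (see \cite[\S5.2]{CCG}).

Take general quadrics $S_i$, together with one cubic if $s$ is odd, with total degree $s$. Take on them sheaves $\FF_i$ as above, with parameters $w_i$ and $v$ adding up to $c$. We can do this so that, for some $w\ge0$, all $w_i\in\{w,w+1\}$ and $3w+1\le2v\le3w+5$. Indeed for fixed $w$ the possible sums form an interval, which ends where the next one begins. Put $\FF'=\bigoplus\FF_i$.

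On $\pp^3$ we have $\mathcal Hom(\FF',\FF')=\bigoplus\OO_{S_i}$, $\sExt^2(\FF',\FF')=0$ and $\sExt^1(\FF_i,\FF_i)=\OO_{S_i}(\deg S_i)$. For $i\ne j$, $\sExt^1(\FF_i,\FF_j)$ is the line bundle $\FF_i^{-1}\otimes\FF_j(\deg S_i)$ on $S_i\cap S_j$. It has degree $8+2(w_i-w_j)\ge6$ on an elliptic quartic, or degree $15\pm(3w_i-2v)\ge10$ on a curve of genus $4$.

Hence $\Ext^2(\FF',\FF')=0$, and $\Ext^1(\FF',\FF')$ generates $\sExt^1(\FF',\FF')$. If there is no cubic, also $\Ext^2(\FF',\FF'(-1))=0$. A neighbourhood $T$ of $\FF'$ in a suitable Quot scheme is therefore smooth, and its tangent space maps onto $\Ext^1(\FF',\FF')$.

Let $x$ be a point lying on exactly $\rho$ of the $S_i$. Near $(x,\FF')$ the universal sheaf is the cokernel of a $\rho\times\rho$ matrix which vanishes at that point. The fibre of $\sExt^1(\FF',\FF')$ at $x$ is the space of all $\rho\times\rho$ matrices, so this matrix defines a smooth map from an open subset of $\pp^3\times T$ to that space. After shrinking $T$, these open sets cover the support.

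The locus of corank $\ge2$ has codimension $4$, so it misses the general fibre. Outside this locus the support is smooth and the sheaf is invertible on it. By generic smoothness the general member $\FF$ is a line bundle on a smooth surface of degree $s$. The other properties follow by semicontinuity.
\end{proof}

\begin{prop}\label{lowspec}
Let $s\ge2$ and $m\ge0$.
\begin{itemize}
\item[(a)] Assume $m\ge s-2$ and $d>\binom{m+2}2-\binom{m-s+2}2$. Then some smooth surface $S$ of degree $s$ contains a smooth connected curve $C$ of degree $d$ and speciality $m-1$, such that $H^0(\OO_S(i))\to H^0(\OO_C(i))$ is bijective for $0\le i\le m$.
\item[(b)] Assume $m<s$, $d\ge\binom{s+1}2$ and $d>\binom{m+2}2$. Then there is a smooth connected curve $C$ of degree $d$ and speciality $m-1$, lying on no surface of degree $<s$, with $h^0(\OO_C(i))=\binom{i+3}3$ for $0\le i\le m$.
\end{itemize}
\end{prop}

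\begin{proof}
(a) Take $\FF$ with $c=d-\binom{m+2}2+\binom{m-s+2}2$ and $j_0=m+2$. By duality $\FF^{-1}$ is $(s-2)$-regular, so the general $C\in|\FF^{-1}(m)|$ is smooth. Its ideal sheaf in $S$ is $\FF(-m)$. This gives the bijections, and in particular $C$ is connected. Since $H^2(\OO_S(m-1))=0$, it also gives $h^1(\OO_C(m))=0$ and $h^1(\OO_C(m-1))=c$. Finally $\deg C=\chi(\OO_C(m))-\chi(\OO_C(m-1))=d$.

(b) Apply (a) with $s$ replaced by the even number $r\in\{m+1,m+2\}$. Then $H^0(\II_C(i))=H^1(\II_C(i))=0$ for $0\le i\le m$, and we have a sequence
$$0\to\OO(-r)\to\II_C\to\FF(-m)\to0 .$$
It shows that $\Ext^2(\II_C,\II_C(-1))=0$, since the four groups
$$H^2(\OO(-1)),\quad H^2(\FF(r-m-1)),\quad H^1(\FF(r-m-3))^\vee,\quad\Ext^2(\FF,\FF(-1))$$
vanish. As $\sExt^1(\II_C,\II_C)$ is the normal bundle $\mathcal N_C$ and $\OO(-1)$ is acyclic, we get $H^1(\mathcal N_C(-1))=0$.

So a general deformation of $C$ meets a fixed plane in $d$ general points (compare \cite{P}), and these lie on no curve of degree $s-1$. The deformation keeps the above vanishings and that of $H^1(\OO_C(m))$. It keeps the speciality because $\chi(\II_C(m-1))=c>0$.
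\end{proof}

\section{Some non-reduced curves}

We now construct the curves to which the remaining examples are linked. They attain Beorchia's bound \cite{B} for the genus of locally Cohen--Macaulay curves. For $\kappa=0$ and for $\kappa\ge\sigma-1$, curves of the same genus as in Proposition \ref{Y} are constructed in \cite{BLS,SS}. We need all $\kappa$, and some control of the singularities.

\begin{defn}
A locally Cohen--Macaulay curve is \emph{mild} if:
\begin{itemize}
\item[(i)] outside a finite set its ideal is $(z,y^p)$, in suitable local coordinates $x,y,z$;
\item[(ii)] at each point it is either a complete intersection, or it is defined by the maximal minors of a $3\times2$ matrix vanishing at the point, in which the two entries of some row have independent differentials.
\end{itemize}
\end{defn}

\begin{rem}\label{bdl}
Let $G=G_1z+G_2y^p$ be prime to $x$. Then $x\cdot(z,y^p)+(G)$ satisfies (ii). This is clear if $G_1$ or $G_2$ is a unit. Otherwise use the matrix with rows $(y^p,G_1)$, $(-z,G_2)$, $(0,x)$, and add a general multiple of the third row to the second.
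\end{rem}

Fix two skew lines $L$ and $L'$. A \emph{transversal} is a line meeting both. The next proof uses the familiar technique of smoothing combs (see \cite[II.7]{K}).

\begin{lemma}\label{comb}
Let $a\ge0$ and let $\ell_1,\dots,\ell_\nu$ be general transversals. Assume either that $\nu\le2a$ and $p$ is $1$ or is congruent to $2$ modulo $3$, or that $\nu\le1$ and $p=3$. Then there is a mild structure $A$ of degree $p$ on $L$, with $\II_L^p\subseteq\II_A$, such that:
\begin{itemize}
\item[(a)] $(\II_A/\II_L^p)(p-1+a)$ is acyclic;
\item[(b)] near $\ell_j\cap L$ the curve $A\cup\ell_j$ lies on a smooth surface; in particular $A\cap\ell_j$ has length $p$.
\end{itemize}
\end{lemma}

\begin{proof}
For $p=1$ take $A=L$.

Let $p\equiv2$. Projection from $L'$ identifies $\pp^3\setminus L'$ with the total space of $\mathcal N=\OO_L(1)^2$. Let $P\to L$ be the smooth fibration whose points are the curvilinear subschemes $Z$ of length $p$ of a fibre of $\mathcal N$, supported at the origin. Let $\mathcal V$ be the bundle on $P$ with fibre $I_Z/\mathfrak m^p$. The sections of $P\to L$ are the primitive structures $A$ of degree $p$, and on such a section $\mathcal V$ is the direct image of $\II_A/\II_L^p$. A transversal $\ell$ contains exactly one scheme $Z(\ell)\in P$, and (b) means that the section passes through $Z(\ell_j)$.

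Let $\mathcal T\subset\mathcal N$ be the line bundle on $P$ of tangent directions. Writing $Z$ as $z=c_1y+\dots+c_{p-1}y^{p-1}$, we see that $T_{P/L}$ has a filtration with quotients $(\mathcal N/\mathcal T)\otimes\mathcal T^{-i}$, $1\le i<p$. On the section given by Theorem \ref{lines} we have $\deg\mathcal T=-(p-2)/3$, so these quotients have degree $\ge2$.

Choose $a$ fibres of $P$. In each of them write the point of this section as $z=\phi(y)$, where $y,z$ are linear coordinates and $\phi'(0)\ne0$. Attach there the rational curve $\{\lambda_0z=\lambda_1\phi(y)\}$, $(\lambda_0:\lambda_1)\in\pp^1$. Mark on it the two points $y=0$ and $z=0$, which are of the form $Z(\ell)$. On this tooth $\mathcal V$ is a sum of copies of $\OO(-1)$, and the above quotients have degrees $i+1\ge2$.

It follows that on the comb $T_{P/L}$, twisted down by the $2a$ marked points, has no $H^1$. Moreover $\mathcal V\otimes\OO_L(p-1+a)$ is acyclic on the comb. Indeed it is acyclic on the teeth, and the kernel of the restriction to the teeth is $\mathcal V(p-1)$ on the original section.

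View the comb as the central fibre of the blow-up of $L\times\mathbb A^1$ at $a$ points. Extend the marked points to sections over $\mathbb A^1$, and lift these to families of points $Z(\ell)$. By the vanishing of $H^1$, the comb deforms to a section of $P\to L$ through $2a$ points $Z(\ell)$ in distinct fibres. This section satisfies (a) and $H^1(T_{P/L}(-2a))=0$, by semicontinuity. The latter allows us to move the transversals to general ones.

Let $p=3$. Let $y,z$ be equations of $L$, and put $Q=f_1y+f_2z$, where $f_1,f_2$ are coprime forms of degree $a+1$ in the equations of $L'$. The surface $Q=0$ is smooth along $L$ and is ruled by transversals. For $\II_D=(Q)+\II_L^2$ we have
$$\II_D/\II_L\II_D=\OO_L(-a-2)\cdot Q\ \oplus\ \OO_L(2a).$$
Map this sheaf onto $\OO_L(2a+1)$ by coprime forms $\phi$ and $x$, of degrees $3a+3$ and $1$, and let $\II_A\subset\II_D$ be the kernel. Then $\II_A/\II_L^3$ is an extension of $\OO_L(-a-3)$ by $\OO_L(-a-3)^2$, which gives (a).

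In local coordinates where $Q=0$ becomes $z=0$, the ideal of $A$ is $(xz-\phi y^2,yz,z^2,y^3)$. At $x=0$ it is given by the matrix with rows $(x,\phi y)$, $(y,z)$, $(z,0)$. Elsewhere $A$ lies on the smooth surface $xz=\phi y^2$, which contains the ruling through any zero of $\phi$. So $A$ is mild and (b) holds for one transversal. All transversals are projectively equivalent, and we are done.
\end{proof}

\begin{prop}\label{Y}
For all $\sigma\ge1$ and $\kappa\ge0$ there is a mild curve $Y=Y_{\sigma,\kappa}$ of degree $\sigma+\kappa$, lying on no surface of degree $<\sigma$, such that
$$h^1(\II_Y(u))=0,\qquad h^2(\II_Y(u))=\binom{\kappa-u}2\qquad(u\ge\sigma-1).$$
In particular $\II_Y$ is $(\max\{\sigma,\kappa\}+1)$-regular, and for $u\ge\sigma$
\begin{equation}\label{hY}
h^0(\II_Y(u))-h^0(\II_Y(u-1))=\binom{u+2}2-\sigma-\min\{\kappa,u\}.
\end{equation}
\end{prop}

\begin{proof}
Assume first $\kappa\le\sigma-2$. It is enough to find a mild $Y$ of degree $\sigma+\kappa$ such that $\II_Y(\sigma-1)$ is acyclic and the general plane section $Z$ has $H^1(\II_Z(\sigma))=0$. As $\deg Z\le2\sigma+1$, the latter holds unless some line meets $Z$ in length $\ge\sigma+2$ \cite[Lemma 34]{BGI}.

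If $\sigma\equiv2\pmod3$ and $\kappa=0$, use Theorem \ref{lines}. Otherwise choose $p$ and $w$ from the following table, where congruences are modulo $3$.
$$
\begin{array}{c|c|l|c}
\sigma&\kappa&\qquad p&w\\\hline
\equiv0&\le2&1&0\\
\equiv0&3,4&3&1\\
\equiv0&\ge5&p\equiv2,\ \ 0\le\kappa-2p-1\le5&2\\
\equiv1&\le\sigma-3&p\equiv2,\ \ \sigma-3\le2p\le\sigma&0\\
\equiv1&\sigma-2&\sigma-2&1\\
\equiv2&1&3&0\\
\equiv2&\ge2&p\equiv2,\ \ 0\le\kappa-p\le2&1
\end{array}
$$
Put $q=\sigma-p-w$ and $\nu=\kappa-wp-\binom w2$. Then $q\ge1$, and either $q=1$ or $q\equiv2$. Moreover $0\le\nu\le2(p+w)$.

\emph{The lines.} If $w\le1$, take general transversals $\ell_1,\dots,\ell_\nu$ and a general plane $\Pi_1$. Here $\nu\le2q$, and $\nu\le1$ if $p=3$.

If $w=2$, take five general lines $\ell_1,\dots,\ell_5$ meeting $L'$ and an auxiliary line skew to it. Choose as $L$ a general line meeting $\ell_1,\ell_2,\ell_3$; it misses $L'$, $\ell_4$ and $\ell_5$. All triples of skew transversals are projectively equivalent, so $\ell_1,\ell_2,\ell_3$ are general transversals. Take general planes $\Pi_1\supset\ell_4$ and $\Pi_2\supset\ell_5$.

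In both cases Lemma \ref{comb}, with $a=q$, gives a curve $A$ of degree $p$ on $L$ satisfying (b) for those $\ell_j$ which meet $L$. With $a=p+w$ it gives a curve $B$ of degree $q$ on $L'$ satisfying (b) for all the $\ell_j$.

\emph{Basic double links.} If $w\ge1$, take $p+1$ planes $\Lambda_j\supset L$, with $\ell_j\subset\Lambda_j$ when $\ell_j$ meets $L$, and general otherwise. Let $G$ be the product of their equations, and let $\pi_i$ be the equation of $\Pi_i$. Put
$$A_0=A,\qquad\II_{A_1}=\pi_1\II_A+(G),\qquad\II_{A_2}=\pi_2\II_{A_1}+(\pi_1G).$$
Thus $A_w$ is the union of $A$, of the lines $\Lambda_j\cap\Pi_i$ with $i\le w$, and of $\Pi_1\cap\Pi_2$ if $w=2$. It is disjoint from $L'$, and it is mild by Remark \ref{bdl}.

The same operations, applied to $\II_L^p$, give a curve $A_w^+\supseteq A_w$ with a linear resolution
$$0\to\OO(-p-w-1)^{p+w}\to\OO(-p-w)^{p+w+1}\to\II_{A_w^+}\to0,$$
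and $\II_{A_w}/\II_{A_w^+}\cong(\II_A/\II_L^p)(-w)$. The ideal sheaf $\II_{A_w^+}\cap\II_{L'}^q=\II_{A_w^+}\otimes\II_{L'}^q$ is resolved by sums of $\OO(-\sigma)$, $\OO(-\sigma-1)$ and $\OO(-\sigma-2)$. So its twist by $\sigma-1$ is acyclic. By Lemma \ref{comb}(a), $\II_{A_w\cup B}(\sigma-1)$ is acyclic too.

\emph{The curve $Y$.} Put $Y=A_w\cup B\cup\ell_1\cup\dots\cup\ell_\nu$. It has degree $\sigma+\kappa$. A line $\ell_j$ which meets $L$ meets $A$ in length $p$, and meets the rest of $A_w$ in $w$ nodes. If $w=2$, each of $\ell_4,\ell_5$ meets $A_w$ in $p+2$ nodes. So $Y$ is mild, and every $\ell_j$ meets $A_w\cup B$ in length $\sigma$. Hence $\II_{A_w\cup B}/\II_Y=\bigoplus\OO_{\ell_j}(-\sigma)$, and $\II_Y(\sigma-1)$ is acyclic.

A line in a general plane meets $A_w$ in length $\le p+w$, and $B$ in length $\le q$. Since the $\ell_j$ are pairwise skew, it meets at most two of them, and at most one if it meets $L'$. So it meets $Y$ in length $\le\sigma+1$, as required.

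Now assume $\kappa\ge\sigma-1$. We add a plane curve (compare \cite[Proposition 6.1]{BLS}). Let $Y'=Y_{\sigma-1,0}$, which is empty if $\sigma=1$ and a line if $\sigma=2$. Let $\pi$ be the equation of a general plane $\Pi$, and let $G$ be a general section of the globally generated sheaf $\II_{Y'}(\kappa+1)$. Put $\II_Y=\pi\II_{Y'}+(G)$. The curve $\pi=G=0$ is reduced by Bertini's theorem, so $Y$ is mild by Remark \ref{bdl}. The sequence
$$0\to\II_{Y'}(-1)\to\II_Y\to\OO_\Pi(-\kappa-1)\to0$$
gives the stated cohomology.
\end{proof}

\section{Sharpness of the bounds}

\begin{lemma}\label{E}
Let $s+3\le\tau\le2s-1$ and $\theta(\tau)\le c\le\theta(\tau+1)-(\tau-s)$. There is an $(s+1)$-regular rank two reflexive sheaf $E$ on $\pp^3$, with $c_1=-\tau$ and $c_2=c$, such that $E(s-1)$ is acyclic and $H^1(E)=0$. Where $E$ is not locally free, it is the cokernel of a map $(x,y,z^l)\colon\OO\to\OO^3$ in suitable local coordinates.
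\end{lemma}

\begin{proof}
If $\tau=2s-1$, then $c=s^2-s+1$. Take the cokernel of a general map $\OO(-s-1)\to\OO(-s)^3$.

Otherwise let $C'$ be a curve of degree $c$ as in Theorem \ref{HHcurves}. By Corollary \ref{rangeB}, $\omega_{C'}(4-\tau)$ has a non-zero section. It gives an extension $0\to\OO(-\tau)\to E\to\II_{C'}\to0$, with the stated local structure. We have $H^1(E)=0$ because $C'$ is connected, and $H^0(E(s-1))=0$. By the same corollary $H^1(E(s-1))=H^1(E(s))=0$. The group $H^3(E(s-2))$ is dual to $H^0(E(\tau-s-2))=0$. Finally the genus of $C'$ gives $\chi(E(s-1))=0$, so $H^2(E(s-1))=0$.
\end{proof}

\begin{thm}\label{sharp}
Let $s\ge2$. Assume one of the following:
\begin{itemize}
\item[(i)] $m\ge s$ and $d\ge\theta(m+3)$;
\item[(ii)] $0\le m<s$, $d\ge\binom{s+1}2$ and $d>\binom{m+2}2$.
\end{itemize}
Then there is a smooth connected curve of degree $d$ and speciality $m-1$, lying on no surface of degree $<s$, for which equality holds in \eqref{genus} and in all the inequalities of Theorem \ref{main}(b) and (c).
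\end{thm}

\begin{proof}
It is enough to obtain $\sum\eta(i)=\sum\Phi(i)$. Case (ii) is Proposition \ref{lowspec}(b), so assume (i).

If $m<s^*$, then $\alpha>(s-1)(m-1)$. So $d>sm-s+3\ge\binom{m+2}2-\binom{m-s+2}2$, and Proposition \ref{lowspec}(a) gives the required curve.

Let $m\ge s^*$. By (i) we have $t\ge m+3$, and $\kappa=0$ if $t=m+3$. We define integers $\tau,\kappa'$ and a sheaf $E$ with $c_1(E)=-\tau$ as follows.
\begin{itemize}
\item[(1)] If $t\ge2s$, put $\tau=t$, $\kappa'=\kappa$ and $E=\OO(-s)\oplus\OO(s-t)$. Here $\kappa<\gamma(t)-\gamma(t-1)\le s-1$.
\item[(2)] If $t<2s$ and $\kappa\le t-s-3$, put $\tau=t$ and $\kappa'=\kappa$. Take $E$ from Lemma \ref{E}, with $c=\theta(t)$.
\item[(3)] If $t<2s$ and $\kappa>t-s-3$, put $\tau=t-1$ and $\kappa'=0$. Take $E$ from Lemma \ref{E}, with $c=\theta(t)-\kappa-1$.
\end{itemize}
The lemma applies in (2) by \eqref{growth}. It applies in (3) because $\kappa>0$ gives $\tau\ge m+3$, and $\alpha>\gamma(t-1)$ gives $c>\theta(\tau)$.

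Put $\sigma=\tau-3-m\ge0$ and $Y=Y_{\sigma,\kappa'}$. If $\sigma=0$, then $\kappa'=0$ and we take $Y$ empty. Move $Y$ away from the points where $E$ is not locally free. In all cases $c_2(E)=d+\deg Y$. The sheaf $\II_Y$ is $(s-1)$-regular in case (1), and $(\tau-s-2)$-regular in the other cases. So it is always $(\tau-s^*-1)$-regular, and $E(\tau)\otimes\II_Y$ is globally generated.

A general section of this sheaf vanishes on a curve $X\supseteq Y$. Let $C$ be the residual of $Y$ in $X$. It has degree $d$.

\emph{Smoothness.} Away from $Y$, the curve $C$ is smooth by Bertini's theorem and by the local structure of $E$. At a given point of $Y$, the two local equations of $X$ are general modulo $\mathfrak m\II_Y$. If $Y$ is a complete intersection there, $C$ misses the point. Otherwise $C$ is defined by a general combination of the rows of the $3\times2$ matrix, so it is smooth there. This disposes of any finite set of points of $Y$.

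Let $U\subset Y_{\rm red}$ be the open set where $\II_Y=(z,y^p)$. There the equations of $X$ are $f_1z+g_1y^p$ and $f_2z+g_2y^p$, and $C$ meets $U$ where $D=f_1g_2-f_2g_1$ vanishes. By global generation, $f_1$ and $f_2$ have no common zero on $U$, and $D|_U$ has simple zeros. At such a zero we have, say, $f_1\ne0$. Then $C$ is defined by $f_1z+g_1y^p$ and $D$, and it is smooth.

\emph{Cohomology.} The sequence $0\to\OO(-\tau)\to E\to\II_X\to0$ corresponds to a section $\xi$ of $\omega_X(4-\tau)$, which generates it near $Y$. So linkage gives
$$0\to\II_X\to\II_C\to\omega_Y(4-\tau)\to0,\qquad0\to\omega_C\to\omega_X\to\OO_Y(\tau-4)\to0 .$$
For $i<s^*$ we have $H^1(\OO_Y(\tau-4-i))=0$ by regularity. Hence
$$h^0(\II_C(i))=h^0(E(i))=\binom{i-s+3}3\qquad(i<s^*),$$
and $C$ lies on no surface of degree $<s$.

For $0\le i\le m$ we have $H^1(\II_Y(\tau-4-i))=0$. So the multiples of $\xi$ in $H^0(\omega_X(-i))$ map onto $H^0(\OO_Y(\tau-4-i))$. Dually, $H^1(\omega_Y(4-\tau+i))\to H^2(\II_X(i))$ is injective, whence $h^1(\II_C(i))\le h^1(E(i))$. For $i=0$ this shows that $C$ is connected. For $i=s^*-1$ it shows, together with \eqref{sum}, that
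$$\sum_{i<s^*}\eta(i)=\sum_{i<s^*}\Phi(i).$$

For $i\ge s^*-1$ we have $H^2(E(i))=H^3(E(i))=0$. So multiplication by $\xi$ identifies $H^0(\OO(\tau-4-i))$ with $H^0(\omega_X(-i))$, and therefore
$$h^1(\OO_C(i))=h^0(\II_Y(\tau-4-i)).$$
Thus $C$ has speciality $\tau-4-\sigma=m-1$. For $s^*\le i\le m$ and $u=\tau-3-i$, Riemann--Roch and \eqref{hY} give
$$\eta(i)=d-i-1-\binom{u+2}2+\sigma+\min\{\kappa',u\}=\alpha-\binom{u+1}2+\min\{\kappa',u\}.$$
This is $\Phi(i)$ in cases (1) and (2). In case (3) we have $\kappa>t-i-3$, and both numbers equal $\alpha-\binom{t-i-3}2$.
\end{proof}

\begin{corol}
Consider the smooth connected curves in $\pp^3$ of degree $d$ and speciality $e$, lying on no surface of degree $<s$.
\begin{itemize}
\item[(a)] If $e\ge s-1$, such curves exist if and only if $d\ge\theta(e+4)$. If $-1\le e\le s-2$ and $d>\binom{s+1}2$, they always exist. In both cases their maximal genus is the right hand side of \eqref{genus}.
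\item[(b)] If $d>(s-1)^2+1$ and such curves exist, then one of them has the least value of $\partial h_N(j)$ for all $j$ at once, and it satisfies $\partial h_N(d-2-i)=\Phi(i)$ for $1\le i\le e+1$.
\end{itemize}
\end{corol}

\begin{proof}
This follows from Theorems \ref{main} and \ref{sharp}. For (b) with $m<s$, note that $(s-1)^2+2\ge\binom{s+1}2$, and that $d>h(m)=\binom{m+2}2$ by Laudal's Lemma.
\end{proof}

\begin{rem}
Two questions are not answered here. For $d\le(s-1)^2+1$ we bound the values $\eta(1),\dots,\eta(s)$ only through their sum. For $e\le s-2$ and $d\le\binom{s+1}2$ we do not determine the maximal genus in general. This last region contains the so-called Range A of Halphen's problem, for which see \cite{BE}.
\end{rem}

\end{document}
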